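\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{Theorem}[subsubsection]{Theorem}
\newtheorem{Proposition}[subsubsection]{Proposition}
\newtheorem{Lemma}[subsubsection]{Lemma}
\newtheorem{Corollary}[subsubsection]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[subsubsection]{Definition}

\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Xf}{\mathfrak{X}}
\newcommand{\Cs}{\mathsf{C}}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
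\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\dlog}{dlog}

\title{Local periods and twisted central $L$-values over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rohrlich proved that the central $L$-value of a weight two newform is nonzero for almost every twist of prime-power conductor. Over a global function field, results of this kind in arbitrary rank have required the field of constants to be large.

We prove such a theorem for $\GL_r$, for every $r$ and over every fixed field of constants, under an ordinarity hypothesis. If a cuspidal representation $\pi$ is ordinary at a place $v$, then $L(1/2,\pi\otimes\chi)$ vanishes for a proportion $O(1/n)$ of the Dirichlet characters $\chi$ modulo $v^n$. This applies to all odd symmetric powers of an ordinary elliptic curve, and to ordinary complete intersections of odd dimension.

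The proof attaches a local $p$-adic period to each vanishing central value. Crew's parabolicity conjecture, now a theorem, shows that this period never comes from a global unit. A reciprocity law shows that for a generic twist it must.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Twists of prime-power conductor}

Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_r$ over a global field. One expects $L(1/2,\pi\otimes\chi)$ to be nonzero for almost all Dirichlet characters $\chi$ whose conductor is a power of a fixed prime. The model result is that of Rohrlich \cite{Roh} for newforms of weight two.

Averaging over $\chi$ becomes harder as $r$ grows. Over $\mathbb{Q}$, with no restriction on the conductor, it gives infinitely many nonvanishing twists for $r=3$ (Luo \cite{Luo}) and $r=4$ (Radziwi\l\l--Yang \cite{RY}). A $p$-adic method reaches higher rank. Dimitrov--Januszewski--Raghuram \cite{DJR} treat ordinary cohomological representations of symplectic type, provided there is a second critical value to show that the $p$-adic $L$-function is nonzero.

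\subsection{The function field setting}

Let $K$ be a global function field with field of constants $\Fq$. As $q\to\infty$, nonvanishing follows from equidistribution. See Katz \cite{KatzWitt} and Sawin \cite{Saw} for prime-power conductors, and Ulmer \cite{Ulm} for twists of fixed order. For fixed $q$ much less is known, even when $r=1$. There are positive proportion results for characters of fixed order (see David--Florea--Lal\'in \cite{DFL} and the references there). Koymans--Pagano--Shusterman \cite{KPS} recently obtained density one for imaginary quadratic characters when $q\equiv1\bmod 8$.

There is also a $p$-adic theory, where $p$ is the characteristic. Tan \cite{TanL} constructs $p$-adic $L$-functions for elliptic curves. He proves in \cite[Theorem 2]{TanSel} that the Selmer group of an abelian variety is cotorsion over a $\Zp^d$-extension ramified at ordinary places, provided the extension contains the constant $\Zp$-extension. The tower cut out by Dirichlet characters contains no such extension. For this tower, Papanikolas \cite{Pap} studies canonical heights on elliptic curves and proves their nondegeneracy under additional hypotheses.

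\subsection{Beyond small rank}\label{sec:setup}

Fix two distinct places $v$ and $\infty$ of $K$, and set
\[
\Gc=\mathbb{A}_K^\times\Big/K^\times K_\infty^\times\prod_{w\neq v,\infty}\Oc_w^\times .
\]
This profinite group contains $1+\mathfrak{m}_v$ as an open subgroup. Let $\Xf_n$ be the finite group of characters of $\Gc$ trivial on $1+\mathfrak{m}_v^n$. For $K=\Fq(t)$ these are the even Dirichlet characters modulo $v^n$.

Fix an isomorphism $\iota\colon\overline{\mathbb{Q}}_p\simeq\mathbb{C}$. The \emph{slopes} of $\pi$ at an unramified place $w$ are the valuations of its Satake parameters, normalized so that the order of the residue field has valuation $1$. They are the same at all but finitely many $w$ (\S\ref{sec:conclusion}), and we call this common multiset the \emph{generic slopes}. We say that $\pi$ is \emph{ordinary at $v$} if it is unramified at $v$, its slopes at $v$ are the generic ones, and none of them lies in the open interval $(-1/2,1/2)$.

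Our main result is the following.

\begin{thm*}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_r(\mathbb{A}_K)$ which is ordinary at $v$, and let $\eta$ be a Hecke character of finite order. Then
\[
\frac{\#\{\chi\in\Xf_n : L(1/2,\pi\otimes\eta\chi)=0\}}{\#\Xf_n}=O(1/n).
\]
\end{thm*}

Theorem \ref{thm:main} is a more precise statement. There is no condition on $p$, on $q$, on $r$, or on the ramification of $\pi$ away from $v$. Letting $\eta$ range over a finite set, we obtain the same bound for all Dirichlet characters of $\Fq[t]$ modulo $mv^n$, with $m$ fixed. We know of no earlier density one theorem for these families in arbitrary rank with $q$ fixed.

\subsection{Remarks on the ordinarity hypothesis}\label{sec:examples}

If the generic slopes of $\pi$ avoid $(-1/2,1/2)$, then $\pi$ is ordinary at all but finitely many places. Ordinary motives of odd weight have this property. By Corollary \ref{cor:geom}, the theorem applies to the central values of
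\begin{itemize}
\item $\Sym^{2j-1}H^1(A)$, for every $j\ge1$, where $A$ is an elliptic curve with good ordinary reduction at $v$;
\item $H^1(A_1)\otimes\cdots\otimes H^1(A_{2j-1})$, where the $A_i$ are abelian varieties with good ordinary reduction at $v$;
\item the middle cohomology of a smooth complete intersection of odd dimension whose reduction at $v$ is smooth and ordinary.
\end{itemize}
The hypothesis is a real restriction. It excludes the trivial representation, and the proof says nothing about representations with a slope in $(-1/2,1/2)$.

\subsection{Proof sketch}

By Abe's theorem \cite{Abe}, the central value of a twist of $\pi$ is essentially $L(M,1)$ for an overconvergent $F$-isocrystal $M$ of weight $-1$. If it vanishes, there is an object $N$ with graded pieces $\one(1)$, $M$, $\one$ in which neither adjacent extension splits. At $v$, Frobenius and the slope filtration allow us to remove the middle piece. What remains is an extension of $\one$ by $\one(1)$ over $K_v$, which we call the \emph{local period} $\per_v(N)$. We prove two statements about it.

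\begin{thm*}[\ref{thm:nonglobal} below]
If $M\not\simeq M^\vee(1)$, then $\per_v(N)$ is not a linear combination of Kummer classes of global units.
\end{thm*}

\begin{thm*}[\ref{thm:bockstein} and \ref{prop:reciprocity} below]
If the twist lies outside the zero set of a certain nonzero $p$-adic measure, then $\per_v(N)$ is such a combination.
\end{thm*}

So the vanishing twists which are not self-dual lie in that zero set, and we count its elements in \S\ref{sec:applications}. We do not need Frobenius to act semisimply on cohomology, nor do we construct a $p$-adic $L$-function.

The local period is a form of the canonical height of Mazur--Tate \cite{MT}. The principle that a nondegenerate height forces generic vanishing of Selmer groups is classical; see Schneider \cite{Sch}. We use it in Nekov\'a\v{r}'s formulation by Bockstein maps \cite{Nek}, with Greenberg's local conditions \cite{Gre}. The first statement rests on the theorem of Tsuzuki \cite{Tsu} and D'Addezio \cite{DA} on $\dagger$-hulls, which Ambrosi \cite{Amb} applied to the extension classes of points on abelian varieties. Lemma \ref{lem:heisenberg} is a familiar argument in the Kummer theory of blended extensions (cf.\ \cite{Ber}). Lemma \ref{lem:localglobal} adapts the comparison of Serre--Tate coordinates with global monodromy due to Chai \cite{Cha}; see also \cite{DvH}.

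\subsection{Notations and Conventions}

We write $C$ for the smooth projective curve with function field $K$. We let $E\subset\overline{\mathbb{Q}}_p$ be a finite extension of $\Qp$, with integers $\Oc_E$ and uniformizer $\varpi$, and enlarge it when convenient.

An $F$-isocrystal is always taken with respect to absolute Frobenius and equipped with an action of $E$. Thus its Frobenius $\ph$ is $E$-linear. Weights are measured by $\iota$. The unit object is $\one$, and $\one(1)$ has slope $-1$ and weight $-2$. We put $M^*=M^\vee(1)$. A subscript $v$ denotes restriction to $K_v$.

Continuous $E$-representations of the fundamental group are identified with convergent unit-root $F$-isocrystals \cite{CrewRep}. Those with finite image are overconvergent. We write $\Fib$ for the mapping fiber of a map of complexes. Appendix \ref{app} reviews $(\ph,\nabla)$-modules, the Kummer map $\kappa$, and the explicit reciprocity law.

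\section{Ordinary $F$-Isocrystals}

\subsection{Slopes}

Let $U\subset C$ be a nonempty open subset containing neither $v$ nor $\infty$. Put $T=C\setminus(U\cup\{v\})$.

\begin{Definition}\label{def:ord}
An overconvergent $F$-isocrystal $M$ on $U$ is \emph{ordinary} if:
\begin{enumerate}
\item it is absolutely irreducible and pure of weight $-1$;
\item its slopes are constant on $U$, and none lies in $(-1,0)$;
\item over some finite separable extension of $K$, it extends as a convergent $F$-isocrystal across a place above $v$, and has the same slopes at that place.
\end{enumerate}
\end{Definition}

\subsubsection{}
A convergent $F$-isocrystal with constant slopes has an increasing slope filtration $S_\bullet$ \cite[2.6.2]{KatzSlope}. It is compatible with tensor operations, and all morphisms are strict for it. For $M$ ordinary we get a sequence of convergent $F$-isocrystals
\[
0\to M^-\to M\to M^+\to0,
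\]
where $M^-$ has slopes $\le-1$ and $M^+$ has slopes $\ge0$. The object $M^*$ is again ordinary, and $(M^*)^+=(M^-)^*$. Any twist of $M$ by a finite-order character of $\pi_1(U)$ is also ordinary.

\subsection{Weights}

\subsubsection{}\label{sss:facts}
For $w\in C\setminus U$, let $\Rc_w$ be the Robba ring at $w$. Let $D$ be an overconvergent $F$-isocrystal on $U$. It is quasi-unipotent over each $\Rc_w$ by the $p$-adic local monodromy theorem \cite{KedMon}, so the following results of Crew \cite[\S\S6, 9, 10]{CrewFin} apply. There is an exact sequence of finite-dimensional spaces
\[
\bigoplus_wH^0(\Rc_w,D)\to H^1_c(U,D)\to H^1(U,D)\to\bigoplus_wH^1(\Rc_w,D).
\]
The space $H^1_c(U,D)$ is dual to $H^1(U,D^*)$, and $H^1(\Rc_w,D)$ is dual to $H^0(\Rc_w,D^*)$. If $D$ is pure of weight $m$, then $H^0(\Rc_w,D)$ has weights $\le m$.

For $M$ pure of weight $-1$, it follows that
\begin{equation}\label{eq:weights}
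1-\ph\ \text{ is bijective on }\ H^0(U,M),\ H^0(\Rc_w,M)\ \text{ and }\ H^1(\Rc_w,M).
\end{equation}
The same holds on any finite cover. Finally, extensions of overconvergent $F$-isocrystals fit into an exact sequence
\[
0\to H^0(U,D)/(1-\ph)\to\Ext^1(\one,D)\to H^1(U,D)^{\ph=1}\to0.
\]

We write $L(M,t)$ for the Euler product of $M$ over the closed points of $U$, a rational function of $t$.

\begin{Lemma}\label{lem:extensions}
If $M$ is ordinary and $L(M,1)=0$, there are nonsplit overconvergent extensions
\[
0\to M\to X\to\one\to0,\qquad 0\to\one(1)\to Y\to M\to0.
\]
\end{Lemma}

\begin{proof}
By the trace formula \cite{ELS}, the $q$-power Frobenius has a nonzero fixed vector in $H^1_c(U,M)$. By Galois descent, so does $\ph$. By \eqref{eq:weights}, $H^1(U,M)^{\ph=1}\neq0$, which gives $X$. By duality, $H^1(U,M^*)^{\ph=1}\ne0$, which gives $Y^*$.
\end{proof}

\section{Construction of the Local Period}

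Throughout this section $M$ is ordinary, and $X$ and $Y$ are extensions as in Lemma \ref{lem:extensions}.

\subsection{Blended extensions}

A \emph{blended extension} of $X$ and $Y$ is an overconvergent extension $N$ of $\one$ by $Y$ whose pushout along $Y\to M$ is $X$. Baer sum gives an action of $\Ext^1(\one,\one(1))$ on blended extensions.

\begin{Lemma}\label{lem:blend}
A blended extension exists.
\end{Lemma}

\begin{proof}
Let a subscript $1$ denote the generalized eigenspace of $\ph$ for the eigenvalue $1$. Since $U$ is affine, \eqref{eq:weights} gives an exact sequence
\[
0\to H^1(U,\one(1))_1\to H^1(U,Y)_1\to H^1(U,M)_1\to0.
\]
It also identifies $H^1(\Rc_w,Y)_1$ with $H^1(\Rc_w,\one(1))_1$, on which $\ph$ is the identity. The map
\[
H^1(U,\one(1))_1\to\bigoplus_wH^1(\Rc_w,\one(1))_1
\]
is injective, because $H^1(C,\one(1))$ has weight $-1$.

Lift the class of $X$ to $\tilde x\in H^1(U,Y)_1$. Then $(1-\ph)\tilde x$ lies in $H^1(U,\one(1))_1$ and vanishes at every $w$, so it is zero. By \ref{sss:facts}, $\tilde x$ comes from an extension $N$. Its pushout is $X$, since $\Ext^1(\one,M)=H^1(U,M)^{\ph=1}$.
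\end{proof}

\subsection{Splittings at $v$}

Let $Y^-\subset Y$ be the preimage of $M^-$.

\begin{Lemma}\label{lem:split}
Over $K_v$ there are a section $s\colon\one\to(X/M^-)_v$ and a retraction $\rho\colon Y^-_v\to\one(1)$.
\end{Lemma}

\begin{proof}
We construct $s$. The same argument for $Y^*$ then gives $\rho$ by duality. Using the trace, we may pass to a finite separable extension of $K$, so we assume that $M$ extends across $v$ with constant slopes.

By \eqref{eq:weights}, the class of $X$ vanishes in $H^1(\Rc_v,M)$. Thus $X$ has trivial local monodromy, and extends across $v$ \cite[Theorem 5.2.1]{KedSS}. The slope filtration extends as well. Evaluate $X/M^-$ on $W(k_v)[[x]]$, with the Frobenius lift $x\mapsto x^p$, where $k_v$ is the residue field.

As $M^+$ has slopes $\ge0$, it has a $\ph$-stable lattice: take lattices in the graded pieces and rescale them. Hence $\ph$ is $x$-adically topologically nilpotent on $xM^+$ and on $M^+dx$, and $1-\ph$ is bijective on both. It is bijective on $M^+/xM^+$ by \eqref{eq:weights}, and therefore on $M^+$. So $1$ has a $\ph$-fixed lift $e\in X/M^-$. Then $\nabla e$ is a $\ph$-fixed element of $M^+dx$, hence zero.
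\end{proof}

\begin{Definition}
Fix $s$ and $\rho$. For a blended extension $N$ we have $N/Y^-=X/M^-$. Pulling back $N_v$ along $s$ gives an extension of $\one$ by $Y^-_v$. The \emph{local period} of $N$ is its pushout along $\rho$:
\[
\per_v(N)\in\Ext^1_{K_v}(\one,\one(1)).
\]
\end{Definition}

Changing $N$ by a global class $\xi\in\Ext^1(\one,\one(1))$ changes $\per_v(N)$ by $\xi_v$.

\section{Monodromy of the Local Period}

\subsection{Statement}

\begin{Theorem}\label{thm:nonglobal}
Let $M$ be ordinary with $M\not\simeq M^*$, and let $N$ be a blended extension of nonsplit extensions $X$ and $Y$. Then
\[
\per_v(N)\notin\kappa\bigl(\Oc(U)^\times\otimes E\bigr).
\]
\end{Theorem}

The proof spans \S\ref{sec:groups}--\ref{sec:proofnonglobal}.

\subsection{Two monodromy groups}\label{sec:groups}

After enlarging $E$, a closed point of $U$ gives an $E$-valued fiber functor. Let $G^\dagger$ and $G$ be the Tannakian groups of $N$ as an overconvergent and as a convergent $F$-isocrystal. Then $G$ is a closed subgroup of $G^\dagger$.

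Let $\mathcal{H}$ be the group of automorphisms of the fiber of $N$ which preserve $\one(1)\subset Y\subset N$ and act trivially on the graded pieces. It is a Heisenberg group with center $Z=\Hom(\one,\one(1))$, where we use the same symbol for an object and its fiber.

\begin{Lemma}\label{lem:heisenberg}
We have $Z\subset G^\dagger$.
\end{Lemma}

\begin{proof}
The quotient $G^\dagger/(G^\dagger\cap\mathcal{H})$ is the group of the semisimple object $\one(1)\oplus M\oplus\one$, so it is reductive. The image of $G^\dagger\cap\mathcal{H}$ in $\mathcal{H}/Z=M\oplus M^*$ is a subrepresentation. If its projection to $M$ were zero, $X$ would be a representation of a reductive group, and would split. Likewise its projection to $M^*$ is nonzero. Since $M$ and $M^*$ are irreducible and not isomorphic, the image is everything. Now take commutators.
\end{proof}

\subsubsection{}\label{sss:hull}
Let $D$ be overconvergent with constant slopes, and let $D_0\subset D$ be a nonzero convergent subobject. Its \emph{$\dagger$-hull} $\overline{D}_0$ is the smallest overconvergent subobject containing it. (The forgetful functor is fully faithful by \cite{KedFull}.) We use the following theorem \cite[Theorem 1.2.2]{DA}; for curves see also \cite{Tsu}:
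\begin{quote}
\emph{The first nonzero steps of the slope filtrations of $D_0$ and $\overline{D}_0$ are equal.}
\end{quote}
It holds with coefficients in $E$, since the hull of an $E$-stable subobject is $E$-stable by minimality.

\begin{Lemma}\label{lem:parabolic}
We have $Z\subset G$.
\end{Lemma}

\begin{proof}
We recall the deduction from \cite{DA}. By Chevalley's theorem, $G$ is the stabilizer of a line in a representation of $G^\dagger$. This line is a convergent subobject $D_0$ of rank one. By \ref{sss:hull}, it is a step of the slope filtration of $\overline{D}_0$.

The group $Z$ preserves the slope filtration of $N$. Indeed, $S_\lambda N$ lies in $Y$ for $\lambda<0$, and contains $\one(1)$ for $\lambda\ge0$. By Lemma \ref{lem:heisenberg} and strictness, $Z$ preserves the slope filtration of every representation of $G^\dagger$. So it stabilizes $D_0$.
\end{proof}

\subsection{Local and global splitting}

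\begin{Lemma}\label{lem:localglobal}
Let $H$ be a convergent unit-root $F$-isocrystal on $U$, and let $\xi$ be a convergent extension of $\one$ by $H(1)$. There is a subobject $H_0\subset H$ such that:
\begin{enumerate}
\item the pushout of $\xi$ to $(H/H_0)(1)$ splits;
\item every morphism $c\colon H_v\to\one$ with $c_*\xi_v=0$ vanishes on $(H_0)_v$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $S$ be a $p$-adic lift of $\Oc(U)$ with a Frobenius lift, and let $S\to S_v$ be a compatible map to a Cohen ring of $K_v$. Let $\widetilde S$ and $\widetilde S_v$ be the $p$-adic completions of their universal \'etale covers. An embedding $K^{\mathrm{sep}}\to K_v^{\mathrm{sep}}$ induces a map $\widetilde S\to\widetilde S_v$. It is injective, because it is so modulo $p$.

Let $V$ be the representation of $\pi_1(U)$ attached to $H$. The form $\omega(\xi)$ of Lemma \ref{lem:form} is a $\pi_1(U)$-invariant element of $V\otimes_{\Zp}(\widetilde S\otimes_S\Omega_S)$. Let $V_0\subset V$ be the smallest $E$-subspace such that $\omega(\xi)$ lies in $V_0\otimes_{\Zp}(\widetilde S\otimes_S\Omega_S)$. It is stable under $\pi_1(U)$, so it defines a subobject $H_0$. Lemma \ref{lem:form} gives (1).

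A morphism $c$ as in (2) defines a linear form on $V$ which kills $\omega(\xi)$ over $\widetilde S_v$. By injectivity it does so over $\widetilde S$, and hence it kills $V_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nonglobal}}\label{sec:proofnonglobal}

Kummer classes of units on $U$ are overconvergent. After changing $N$ by such a class, we may suppose for contradiction that $\per_v(N)=0$.

The part of $N$ with slopes in $[-1,0]$ is a convergent extension
\[
0\to A(1)\to N^\flat\to B\to0
\]
with $A$ and $B$ unit-root. Put $H=\Hom(B,A)$, and let $\xi$ be the corresponding extension of $\one$ by $H(1)$. The maps $N\to\one$ and $\one(1)\to N$ induce $B\to\one\to A$. We view the composite as a morphism $j\colon\one\to H$.

Since $Y^-=S_{-1}N$, the section $s$ takes values in $B_v$, and $\rho$ factors through $A_v(1)$. Define $c\colon H_v\to\one$ by $h\mapsto\rho\circ h\circ s$. Then
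\[
c\circ j=1\qquad\text{and}\qquad c_*\xi_v=\per_v(N)=0.
\]
Let $H_0$ be as in Lemma \ref{lem:localglobal}. By part (2), $j$ does not factor through $H_0$.

On the other hand, take $1\ne z\in Z(E)$. By Lemma \ref{lem:parabolic}, $z$ acts on the fibers of all the objects above. It acts trivially on $\one(1)$, $A$ and $B$. On the extension $\xi$, it moves a lift of $1$ by a generator of the line $j(\one)(1)$. By part (1), it acts trivially on the pushout of $\xi$ to $(H/H_0)(1)$. Hence $j$ factors through $H_0$, a contradiction. \qed

\section{Selmer Complexes in Families}

\subsection{Setup}

The torsion subgroup $\Delta$ of $\Gc$ is finite, and $\Gc\simeq\Delta\times\Gamma$ with $\Gamma$ a countable product of copies of $\Zp$. The ring $\Lambda=\Oc_E[[\Gamma]]$ is a domain. We fix an ordinary $M$.

\subsubsection{}
By the local monodromy theorem, weak approximation and Krasner's lemma, there is a finite separable extension $K'/K$ with two properties: $M$ becomes unipotent at all places above $T$, and there is exactly one place $v'$ above $v$. Let $C'$ be the corresponding curve, and let $U'$ and $T'$ be the preimages of $U$ and $T$.

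Lift $C'$, $T'$ and $v'$ to the Witt vectors. Let $R$ and $R_0$ be the $p$-adically complete coordinate rings lifting $C'\setminus\{v'\}$ and $U'$. Let $S$ be the Cohen ring of $K'_{v'}$ obtained by completing at $v'$. Choose a Frobenius lift $\sigma$ on $R$ compatible with the log structure along $T'$. It extends to $R_0$ and to $S$. Write $\Omega$ for differentials with log poles along $T'$.

An overconvergent $F$-isocrystal $D$ on $U'$ which is unipotent along $T'$ has a canonical logarithmic extension across $T'$, and this construction is an exact tensor functor \cite[Theorem 6.4.5]{KedSS}. It gives a finite projective $R[1/p]$-module $D_R$ with a log connection and a Frobenius.

\subsubsection{}
With the complex $\Cs$ of \ref{sss:complex}, define
\[
\Sel(M)=\Fib\bigl(\Cs(M_R)\to\Cs(M^+_S)\bigr).
\]
The same formula makes sense after twisting by any representation of $\Gamma$, since such a representation is unramified away from $v$.

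For a continuous homomorphism $\ell\colon\Gamma\to\Zp$, the character $1+\epsilon\ell$, with $\epsilon^2=0$, is an extension of the trivial character by itself. Twisting by it gives a connecting map, the \emph{Bockstein}
\[
\beta_\ell\colon H^1\Sel(M)\to H^2\Sel(M).
\]
We use the same notation for the other complexes below. All maps between them commute with $\beta_\ell$.

\subsection{Generic vanishing of Bockstein maps}

\begin{Theorem}\label{thm:bockstein}
There is a nonzero $\theta\in\Lambda$ with the following property. If $\chi$ is a finite-order character of $\Gamma$ and $\theta(\chi)\neq0$, then $\beta_\ell$ vanishes on $H^1\Sel(M\otimes\chi)$ for every $\ell$.
\end{Theorem}

The proof spans \ref{sss:lattices}--\ref{sss:perfect}.

\subsubsection{Integral structures}\label{sss:lattices}
Over $R_0$, split the slope filtration as a filtration of modules, so that $M=\bigoplus_iM_i$ with slopes $\lambda_1<\lambda_2<\cdots$. Choose $\alpha_i\in E$ of valuation $\lambda_i$, where $p$ has valuation $1$. The diagonal block of $\ph$ on $M_i$ is $\alpha_i\ph_i$ with $\ph_i$ unit-root. A stable lattice in the corresponding representation gives a lattice $L_i\subset M_i$. It is stable under the diagonal block of $\nabla$, and $\ph_i$ induces $\sigma^*L_i\simeq L_i$.

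The off-diagonal blocks of $\ph$ and $\nabla$ are bounded and strictly triangular. Replacing $L_i$ by $\varpi^{mi}L_i$ with $m$ large makes them as divisible by $\varpi$ as we wish. Put
\[
(a_i,b_i)=
\begin{cases}
(1,1)&\text{if }\lambda_i\ge0,\\
(\alpha_i^{-1},(p\alpha_i)^{-1})&\text{if }\lambda_i\le-1.
\end{cases}
\]
These lie in $\Oc_E$. The de Rham complex of $M$ over $R_0$ now has subcomplexes
\[
\mathcal{A}=\Bigl[\bigoplus a_iL_i\to\bigoplus b_iL_i\otimes\Omega\Bigr]\ \subset\
\mathcal{B}=\Bigl[\bigoplus L_i\to\bigoplus L_i\otimes\Omega\Bigr].
\]
We have $\ph(\mathcal{A})\subset\mathcal{B}$, because $\sigma^*$ is divisible by $p$ on $\Omega$. All these maps are diagonal modulo $\varpi$.

Intersect $\mathcal{A}$ and $\mathcal{B}$ with the de Rham complex of $M_R$ to get $\mathcal{A}_R$ and $\mathcal{B}_R$. Their terms are finitely generated $R$-modules which generate the corresponding terms over $R_0$. To see this, choose a projective $R$-lattice $P$ in the term of the de Rham complex; a reflexive lattice will do, as $R$ is regular of dimension two. The given $R_0$-lattice lies between $p^mP_{R_0}$ and $p^{-m}P_{R_0}$ for some $m$. Moreover $P[1/p]\cap P_{R_0}=P$, and $R_0/p^{2m}$ is a localization of $R/p^{2m}$.

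Let $\mathcal{A}^+_S$ and $\mathcal{B}^+_S$ be the quotient complexes over $S$ formed by the indices with $\lambda_i\ge0$. Then
\[
\mathcal{K}_0=\Fib\Bigl(\Fib(\mathcal{A}_R\xrightarrow{1-\ph}\mathcal{B}_R)\to\Fib(\mathcal{A}^+_S\xrightarrow{1-\ph}\mathcal{B}^+_S)\Bigr)
\]
is a bounded complex of complete torsion-free $\Oc_E$-modules, and $\mathcal{K}_0[1/p]=\Sel(M)$.

\begin{Lemma}\label{lem:finite}
The complex $\mathcal{K}_0/\varpi$ has finite cohomology groups.
\end{Lemma}

\begin{proof}
We work in the category of abelian groups modulo finite groups. Put $\overline R=R/p$. In this proof, a \emph{lattice} in a finite-dimensional $K'$-vector space is a finitely generated $\overline R$-submodule which spans it. Any two lattices are commensurable, so they are canonically isomorphic in our category. Frobenius, connections and the Cartier operator carry lattices into lattices.

Let $V_i$ be the generic fiber of $L_i/\varpi$. The terms of $\mathcal{A}_R/\varpi$ and $\mathcal{B}_R/\varpi$ are lattices in $\bigoplus V_i$ or $\bigoplus V_i\otimes\Omega$. As all maps are diagonal, we may treat each $i$ separately, and choose the lattices $P\subset V_i$ and $P^1\subset V_i\otimes\Omega$ freely.

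Suppose $\lambda_i\le-1$. There is no term at $v'$. The Cartier operator $\mathcal{C}$ gives a sequence
\[
0\to P\xrightarrow{\ph_i}P\xrightarrow{\nabla}P^1\xrightarrow{\mathcal{C}}P^1\to0 .
\]
It is exact modulo finite groups. Indeed, for suitable lattices it is a generically exact complex of finitely generated $\overline R$-modules, with $\overline R$ acting on the two middle terms through Frobenius. The differential of $\mathcal{A}$ is $p\nabla$, which is zero modulo $\varpi$. Also $a_i\equiv0$, and $\sigma^*/p$ lifts the inverse Cartier operator. So $1-\ph$ induces an isomorphism on $H^0$, and on $H^1$ it induces the endomorphism $b_i\mathcal{C}-1$ of $P^1$.

Allowing poles of high order along $T'$, we may take $P^1$ stable under $\mathcal{C}$ and $\Oc_E$. Filter it by the order of the pole at $v'$. The steps are finite, and $\mathcal{C}$ strictly lowers every sufficiently large pole order. Thus $\mathcal{C}$ is locally nilpotent modulo a finite stable subgroup, and $b_i\mathcal{C}-1$ is invertible in our category.

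Suppose $\lambda_i\ge0$. The global complex injects into the local one, so we consider the quotient. On its terms involving $\Omega$, the map $1-\ph$ is the identity. On the other terms it is $1-\alpha_i\ph_i$, acting on
\[
Q=(V_i\otimes_{K'}K'_{v'})/P .
\]
Imposing zeros of high order along $T'$, we may take $P$ stable under $\ph_i$ and $\Oc_E$. The local sections vanishing to sufficiently high order at $v'$ inject into $Q$, with finite index by Riemann--Roch. On them $\ph_i$ is topologically nilpotent, so $1-\alpha_i\ph_i$ is bijective.
\end{proof}

\subsubsection{The universal twist}\label{sss:perfect}
For an open ideal $I\subset\Lambda$, the character $\Gamma\to(\Lambda/I)^\times$ defines a $(\ph,\nabla)$-module of rank one over $R\otimes\Lambda/I$. It is trivial modulo the maximal ideal of $\Lambda$, so it is free, and we choose compatible generators. Twisting multiplies $\ph$ by a unit and adds a $1$-form to $\nabla$. Both operations respect the lattices of \ref{sss:lattices}. We obtain a complex $\mathcal{K}$ with terms $\varprojlim_I\mathcal{K}_0^j\otimes\Lambda/I$, whose reduction modulo the maximal ideal is $\mathcal{K}_0/\varpi$.

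Decompose $\mathcal{K}_0^j/\varpi=\overline H^j\oplus\overline B^j\oplus\overline D^j$, so that the differential kills the first two summands and maps $\overline D^j$ isomorphically onto $\overline B^{j+1}$. Lifting bases gives $\mathcal{K}^j=H^j\oplus B^j\oplus D^j$. The component $D^j\to B^{j+1}$ of the differential is invertible over each Artinian ring $\Lambda/I$, and hence in the limit. Gaussian elimination then writes $\mathcal{K}$ as the sum of a contractible complex and a complex $\mathcal{K}_{\min}$ with terms $H^j$. By Lemma \ref{lem:finite}, these are free of finite rank. The decomposition survives specialization, so $\mathcal{K}_{\min}$ computes the Selmer complex of each twist $\chi$ and $\chi(1+\epsilon\ell)$.

For each differential of $\mathcal{K}_{\min}$, choose a nonzero minor of the largest possible size. Let $\theta$ be their product. Over $\Lambda[1/\theta]$ the image of each differential is a direct summand, so cohomology commutes with base change. If $\theta(\chi)\ne0$, then $\chi(1+\epsilon\ell)$ sends $\theta$ to a unit. Therefore
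\[
H^1\Sel\bigl(M\otimes\chi(1+\epsilon\ell)\bigr)\to H^1\Sel(M\otimes\chi)
\]
is surjective, which means that $\beta_\ell=0$. \qed

\subsection{Reciprocity}

The next result applies equally to each $M\otimes\chi$, with the same cover $C'$.

\begin{Proposition}\label{prop:reciprocity}
Suppose that $\beta_\ell$ vanishes on $H^1\Sel(M)$ for every $\ell$. Then every blended extension $N$ satisfies
\[
\per_v(N)\in\kappa\bigl(\Oc(U)^\times\otimes E\bigr).
\]
\end{Proposition}

\begin{proof}
The objects $Y$ and $N$ are unipotent along $T'$. Put $\Sel(Y)=\Fib(\Cs(Y_R)\to\Cs(M^+_S))$, so that
\begin{equation}\label{eq:triangle}
0\to\Cs(\one(1)_R)\to\Sel(Y)\to\Sel(M)\to0
\end{equation}
is exact. In the derived category we have a map
\[
\rho_*\colon\Sel(Y)\to\Fib\bigl(\Cs(Y_S)\to\Cs(M^+_S)\bigr)\simeq\Cs(Y^-_S)\xrightarrow{\rho}\Cs(\one(1)_S).
\]
On $\Cs(\one(1)_R)$ it is restriction to $S$. The pair $(N,s)$ defines a class $\nu\in H^1\Sel(Y)$, and $\rho_*\nu$ is the restriction of $\per_v(N)$ to $K'_{v'}$.

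Let $\ell\colon\Gamma\to\Zp$ vanish on the Frobenius elements at all places of $T$. By hypothesis, $\beta_\ell\nu$ maps to zero in $H^2\Sel(M)$. By \eqref{eq:triangle}, it is the image of a class $\zeta\in H^2\Cs(\one(1)_R)$.

For $w\in T'$ and a log module $D$, let $\Cs_w(D)$ be the mapping fiber of $1-\ph$ on the residue complex $[D_w\to D_w(-1)]$. This last complex computes $H^*(\Rc_w,D)$. So $\Cs_w(M)$ is acyclic by \eqref{eq:weights}, and $\Cs_w(\one(1))\to\Cs_w(Y)$ is a quasi-isomorphism. The map $\beta_\ell$ vanishes on the cohomology of $\Cs_w(Y)$, since $\ell$ is trivial at $w$. Hence $\zeta$ vanishes in $H^2\Cs_w(\one(1))$, and so $\Tr\Res_w\zeta=0$. The residue theorem now gives
\[
0=\inv(\zeta|_S)=\inv\beta_\ell(\rho_*\nu).
\]

By Proposition \ref{prop:witt}, we may write $\per_v(N)=\kappa(u)$ with $u\in\widehat{K_v^\times}\otimes_{\Zp} E$. The same proposition turns the last equation into $[K'_{v'}:K_v]\,\ell(\rec u)=0$.

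The quotient of $\Gc$ by the Frobenius elements at $T$ contains $K_v^\times/\overline{\Oc(U)^\times}$ as a subgroup of finite index. So every continuous homomorphism $K_v^\times\to\Zp$ which kills $\Oc(U)^\times$ has a nonzero multiple of the form $\ell\circ\rec$, with $\ell$ as above. Every such homomorphism therefore kills $u$. As $\widehat{K_v^\times}$ is a product of copies of $\Zp$ and $\Oc(U)^\times$ is finitely generated, $u$ lies in the $E$-span of $\Oc(U)^\times$.
\end{proof}

\begin{Corollary}\label{cor:measure}
Let $M$ be ordinary and let $\theta$ be as in Theorem \ref{thm:bockstein}. Let $\chi$ be a finite-order character of $\Gamma$ with $L(M\otimes\chi,1)=0$. Then either $\theta(\chi)=0$ or $M\otimes\chi\simeq(M\otimes\chi)^*$.
\end{Corollary}

\begin{proof}
Lemmas \ref{lem:extensions} and \ref{lem:blend} give a blended extension $N$ for $M\otimes\chi$. If both conclusions fail, Theorem \ref{thm:nonglobal} contradicts Proposition \ref{prop:reciprocity}.
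\end{proof}

\section{Applications to Central Values}\label{sec:applications}

\subsection{Zeros of a measure}

Monsky \cite{Mon} described the zeros of a measure on $\Zp^d$. We need a bound that is uniform in infinitely many variables.

\begin{Lemma}\label{lem:zeros}
Let $0\neq\theta\in\Lambda$. There are a group $\Xi\simeq\Qp/\Zp$ of characters of $\Gamma$ and a constant $c$ such that:
\begin{enumerate}
\item every coset of $\Xi$ in the group of finite-order characters of $\Gamma$ contains at most $c$ zeros of $\theta$;
\item $\#(\Xi\cap\Xf_n)\ge n/c$ for all $n\geq 1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $k_E$ be the residue field of $E$. Dividing by a power of $\varpi$, we may assume that the reduction $\overline\theta\in k_E[[\Gamma]]$ is nonzero. It stays nonzero on some quotient $\Zp^d$. If $d\ge2$, the primitive elements $\gamma\in\Zp^d$ give infinitely many nonassociate primes $\gamma-1$ in the factorial ring $k_E[[\Zp^d]]$. One of them does not divide the image of $\overline\theta$. By induction there is a surjection $\ell\colon\Gamma\to\Zp$ with $\ell_*\overline\theta\neq0$. For some $m$, this persists when $\ell$ is changed modulo $p^m$.

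Let $x$ be a uniformizer at $v$. The group $1+\mathfrak{m}_v$ has a topological $\Zp$-basis of elements $1+bx^i$, where $p\nmid i$ and $b$ runs through an $\mathbb{F}_p$-basis of $k_v$. The values of $\ell$ on this basis tend to zero. As $1+\mathfrak{m}_v$ has finite index in $\Gamma$, we can change $\ell$ modulo $p^m$ so that these values vanish for all $i$ beyond some $i_0$. Let $\Xi$ be the group of finite-order characters which factor through $\ell$.

The group $1+\mathfrak{m}_v^n$ is topologically generated by the elements $(1+bx^i)^{p^e}$ with $ip^e\ge n$. Its image under $\ell$ therefore has index at least $n/i_0$ in $\Zp$. This proves (2).

On a coset $\chi\Xi$, the values of $\theta$ are those of a power series in one variable at the points $\zeta-1$, for $\zeta\in\mu_{p^\infty}$. The values of $\chi$ are $p$-power roots of unity, so the reduction of this series is $\ell_*\overline\theta$, whatever $\chi$ is. Weierstrass preparation gives (1).
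\end{proof}

\subsection{Conclusion}\label{sec:conclusion}

Let $\pi$ be a unitary cuspidal representation of $\GL_r(\mathbb{A}_K)$. It is a twist, by a character of the degree, of a representation whose central character has finite order. By Abe \cite{Abe}, on any nonempty open set where $\pi$ is unramified there is an absolutely irreducible overconvergent $F$-isocrystal $M_\pi$ whose Frobenius eigenvalues are the Satake parameters. It is pure of weight $0$ by Lafforgue's proof of the Ramanujan conjecture \cite{Laf}. Its Newton polygon is constant on a dense open set, and elsewhere lies on or above the generic one, with the same endpoints \cite[2.3.1]{KatzSlope}.

\begin{Theorem}\label{thm:main}
Suppose $\pi$ is ordinary at $v$, and let $\eta$ be a Hecke character of finite order. There are a group $\Xi\simeq\Qp/\Zp$ of characters of $\Gc$ and a constant $c$ such that $\#(\Xi\cap\Xf_n)\ge n/c$ for all $n\geq1$, and such that every coset of $\Xi$ in $\bigcup_n\Xf_n$ contains at most $c$ characters $\chi$ with
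\[
L(1/2,\pi\otimes\eta\chi)=0.
\]
In particular, the proportion of such $\chi$ in $\Xf_n$ is at most $c^2/n$.
\end{Theorem}

\begin{proof}
Choose $U$ avoiding $v$ and $\infty$, on which $\pi$ and $\eta$ are unramified and the slopes are constant. Let $M$ be the twist of $M_\pi\otimes\eta$ by $q^{-\deg/2}$. Then $M$ is ordinary in the sense of Definition \ref{def:ord}. Since $L(M\otimes\chi,1)$ is the central value with finitely many Euler factors removed, it vanishes whenever the central value does.

Apply Corollary \ref{cor:measure} to $M\otimes\delta$ for each character $\delta$ of $\Delta$. Let $\theta$ be the product of the resulting measures, and take $\Xi$ from Lemma \ref{lem:zeros}. It remains to count the $\chi$ in a coset of $\Xi$ with $M\otimes\chi\simeq(M\otimes\chi)^*$. Taking determinants, this isomorphism determines $\chi^{2r}$. So there are at most $2r$ such $\chi$ in each coset.

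For the last assertion, partition $\Xf_n$ into cosets of $\Xi\cap\Xf_n$.
\end{proof}

\begin{Corollary}\label{cor:geom}
Let $V$ be an $l$-adic representation of the Galois group of $K$, with $l\ne p$. Suppose it is unramified almost everywhere and at $v$, and is pure of weight $2j-1$ with algebraic Frobenius eigenvalues. Suppose its slopes at $v$ are the generic ones, and none lies in $(j-1,j)$. Then the central value $L(V\otimes\chi,s)|_{s=j}$ vanishes for a proportion $O(1/n)$ of the $\chi\in\Xf_n$.
\end{Corollary}

\begin{proof}
By \cite{Laf}, the irreducible constituents of $V$ correspond, after a shift by $j-1/2$, to unitary cuspidal representations unramified at $v$. It suffices to show that each has generic slopes at $v$.

Attach to a multiset of slopes the function $t\mapsto\sum_\lambda\min(\lambda-t,0)$. This function determines the multiset, is additive in direct sums, and can only increase under specialization. So if it does not increase at $v$ for $V$, it does not increase for any constituent.
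\end{proof}

\subsubsection{}
In the examples of \S\ref{sec:examples}, the Newton polygon at $v$ equals the Hodge polygon. By Mazur's inequality, the Hodge polygon is a lower bound at every good place. So the slopes at $v$ are the generic ones. They are integers, and Corollary \ref{cor:geom} applies.

\appendix

\section{Background on $(\ph,\nabla)$-Modules}\label{app}

\subsection{Extensions and differential forms}

\subsubsection{}\label{sss:complex}
Let $S$ be a $p$-adic lift of a smooth affine curve, or a Cohen ring of a local field of characteristic $p$. Fix a Frobenius lift $\sigma$. A convergent $F$-isocrystal is a finite projective $S\otimes_{\Zp}E$-module $D$ with a connection and a horizontal isomorphism $\sigma^*D\simeq D$. We set
\[
\Cs(D)=\Fib\Bigl([D\xrightarrow{\nabla}D\otimes\Omega]\xrightarrow{1-\ph}[D\xrightarrow{\nabla}D\otimes\Omega]\Bigr),
\]
and use the same formula for log connections. We have $H^1\Cs(D)=\Ext^1(\one,D)$: a lift $e$ of $1$ in an extension gives the cocycle $(\nabla e,(1-\ph)e)$.

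\subsubsection{}
Suppose there are no log poles. The map $\sigma$ is finite flat of degree $p$. Its trace, divided by $p$, defines an endomorphism $\psi$ of the de Rham complex of $D$ with $\psi\ph=1$. If $H$ is unit-root, then $\psi$ is divisible by $p$ on a lattice in $H(1)$, because Frobenius is inseparable. On $\one(1)\otimes\Omega$ it lifts the Cartier operator.

So $1-\psi$ is bijective on $H(1)$. In an extension $\xi$ of $\one$ by $H(1)$, the element $1$ therefore has a unique $\psi$-fixed lift $e$. Put
\[
\omega(\xi)=\nabla e\in(H(1)\otimes\Omega)^{\psi=1}.
\]
This is linear in $\xi$, functorial in $H$, and compatible with restriction from a curve to a local field.

\begin{Lemma}\label{lem:form}
The extension $\xi$ splits if and only if $\omega(\xi)=0$.
\end{Lemma}

\begin{proof}
A splitting is fixed by $\psi$, so it equals $e$. Conversely, suppose $\nabla e=0$. Then $\ph e-e$ is horizontal and killed by $\psi$. On the finite-dimensional space of horizontal sections, $\ph$ is bijective, and hence so is $\psi$. Thus $\ph e=e$.
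\end{proof}

\subsection{Kummer classes and Witt's formula}

A unit $u$ modulo $p$ has a Kummer class $\kappa(u)\in\Ext^1(\one,\one(1))$. For a lift $\tilde u$, it is given by the cocycle
\[
\bigl(\dlog\tilde u,\ p^{-1}\log(\tilde u^p/\sigma\tilde u)\bigr).
\]
On a curve we may take $\tilde u$ overconvergent, so $\kappa(u)$ is overconvergent.

Now let $S$ be a Cohen ring of a local field $L$. Let $\widehat{L^\times}$ be the $p$-adic completion of $L^\times$, and let $\rec$ be the reciprocity map. The residue, followed by the trace down to $\Qp$, defines
\[
\inv\colon H^2\Cs(\one(1))\to E.
\]
The cocycle above is integral, so $\kappa$ extends to $\widehat{L^\times}\otimes_{\Zp}E$, compatibly with finite separable extensions of $L$.

\begin{Proposition}\label{prop:witt}
The map $\kappa\colon\widehat{L^\times}\otimes_{\Zp}E\to\Ext^1_L(\one,\one(1))$ is surjective. For every continuous $\Zp$-valued homomorphism $\ell$ on the Galois group of $L$, we have
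\[
\inv\beta_\ell\kappa(u)=\pm\ell(\rec u).
\]
\end{Proposition}

\begin{proof}
This is classical, and we only translate it into our notation. Each $u\in L^\times$ has a Coleman lift $\tilde u$, fixed by the norm along $\sigma$, and $\omega(\kappa(u))=\dlog\tilde u$. An integral $\psi$-fixed form reduces to a form fixed by the Cartier operator, which is logarithmic. Successive approximation and Lemma \ref{lem:form} give surjectivity.

Let $f\in S$ correspond to $\ell$ under Artin--Schreier--Witt theory. Up to the sign of $f$, twisting by $1+\epsilon\ell$ replaces $\psi$ by $\psi\circ(1-\epsilon f)$. The complex $\Cs(D)$ maps naturally to the analogous complex formed with $\psi-1$, and for $D=\one(1)$ this map respects $\inv$. In the latter complex, $\kappa(u)$ is represented by $(\dlog\tilde u,0)$, and its Bockstein by $\pm\psi(f\dlog\tilde u)$. Hence
\[
\inv\beta_\ell\kappa(u)=\pm\Tr\Res(f\dlog\tilde u).
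\]
The right side is $\pm\ell(\rec u)$ by Witt's explicit reciprocity law \cite{Wit}, in the form given by Fontaine \cite[\S2.4]{Fon}.
\end{proof}

\end{document}
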